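# The query and communication complexity of approximate Nash equilibrium is a channel capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many of the $k^n$ pure profiles of an $n$-player, $k$-action game must be inspected to find an $\varepsilon$-Nash equilibrium? For every fixed $k\ge2$ and $0<\varepsilon<1/2$, we show that the answer is $2^{(C+o(1))n}$, where $C$ is the Shannon capacity of the $k$-ary symmetric channel with error probability $\varepsilon$. The same formula gives the randomized communication complexity, and a non-adaptive algorithm attains it. For binary actions this determines the exponent at every nontrivial accuracy. We also show that $\varepsilon$-well-supported equilibria require $k^{n-o(n)}$ queries for every $\varepsilon<1$, and that $\varepsilon$-Nash equilibria require exponentially many queries for every $\varepsilon<1-1/k$.

## 1. Introduction

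A game has $n$ players with action set $[k]$ and payoffs $u_i:[k]^n\to[0,1]$. A mixed profile $x$ is an *$\varepsilon$-Nash equilibrium* ($\varepsilon$-NE) if no player gains more than $\varepsilon$ by deviating. It is *$\varepsilon$-well-supported* ($\varepsilon$-WSNE) if every action played with positive probability is within $\varepsilon$ of a best response.

A *payoff query* names a pure profile and returns the $n$ payoffs. In the *communication model*, player $i$ knows only $u_i$, and the players broadcast bits and share public coins. Algorithms and protocols are randomized and computationally unbounded, and must succeed with probability $2/3$ on every game. Throughout, $k$ and $\varepsilon$ are fixed, $n\to\infty$, and logarithms are base 2.

### Previous work

Fearnley, Gairing, Goldberg and Savani [1] introduced payoff query complexity. They asked when an equilibrium can be found from a small fraction of the $k^n$ profiles.

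For binary actions and a sufficiently small constant $\varepsilon$, the following lower bounds are known.

- Babichenko [2] proved that $\varepsilon$-WSNE needs $2^{\Omega(n)}$ queries.
- Chen, Cheng and Tang [3] proved $2^{\Omega(n/\log n)}$ for $\varepsilon$-NE, and Rubinstein [4] improved this to $2^{\Omega(n)}$.
- Babichenko and Rubinstein [5] proved that $\varepsilon$-NE needs $2^{\Omega(n)}$ bits of communication.

These results leave the base of the exponential undetermined and do not cover moderate $\varepsilon$. For two players and small constant $\varepsilon$, Göös and Rubinstein [6] obtained the sharp exponent, $k^{2-o(1)}$ as $k\to\infty$.

At large $\varepsilon$, computational hardness is known. Deligkas, Fearnley, Hollender and Melissourgos [7] proved PPAD-hardness in two-action graphical games, for $\varepsilon$-NE with $\varepsilon<1/2$ and for $\varepsilon$-WSNE with $\varepsilon<1$. Deng, Li, Wang and Zhang [8] proved conditional hardness of $\varepsilon$-NE for every $\varepsilon<1$, with constantly many players and growing action sets. Neither work determines a query exponent.

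### New results

Let $h$ be the binary entropy function and put
$$C_k(p)=\log k-h(p)-p\log(k-1).$$
This is the capacity of the channel that, with probability $p$, replaces a symbol of $[k]$ by a uniformly random different symbol.

**Theorem 1.** *Let $k\ge2$ and $0<\varepsilon<1/2$. The query complexity and the communication complexity of finding an $\varepsilon$-NE are both*
$$2^{(C_k(\varepsilon)+o(1))\,n}.$$
*The upper bound is non-adaptive and holds for all $0<\varepsilon<1-1/k$. The lower bound holds for payoffs in $\{0,1\}$, even when the payoff functions are divided between just two parties.*

For binary actions the complexity is thus $\big(2\,\varepsilon^{\varepsilon}(1-\varepsilon)^{1-\varepsilon}+o(1)\big)^n$. The base is about $1.445$ at $\varepsilon=0.1$ and about $1.140$ at $\varepsilon=0.25$. At $\varepsilon\ge1/2$ no queries are needed.

**Theorem 2.** *Let $k\ge2$ and $0<\varepsilon<1$. The query complexity and the communication complexity of finding an $\varepsilon$-WSNE are both $k^{(1+o(1))n}$.*

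**Theorem 3.** *Let $k\ge2$ and $0<\varepsilon<1-1/k$. Finding an $\varepsilon$-NE requires $2^{\Omega(n)}$ queries.*

The uniform profile is always a $(1-1/k)$-NE. By Theorem 3, no algorithm with subexponentially many queries improves on this guarantee by a constant.

The communication bounds also apply to the other query models proposed in [1], such as best-response, mixed-profile and noisy queries, provided each answer has $\mathrm{poly}(n)$ bits. Each player simply broadcasts its own part of the answer.

### Why capacity appears

A player who is paid 1 for one action and 0 for the others may still disobey with probability $\varepsilon$. An approximate equilibrium therefore passes the best responses through a noisy channel. An algorithm can add this noise on purpose, after which about $2^{C_k(\varepsilon)n}$ random profiles determine all expected payoffs approximately.

Conversely, a hard game can use a capacity-achieving code to store about $C_k(\varepsilon)n$ bits in the players' actions. These bits name a vertex on a hidden path. The difficulty is to follow the path while keeping essentially one copy of the name, and while giving the players who store it payoff gaps close to 1.

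We build on ideas from earlier lower bounds: reversing the flow around a hidden path [9], encoding vertices by error-correcting codes [4], letting players announce private data [5], and using gates that need to work only on clean inputs [7]. We replace the high-dimensional Brouwer function of [4, 5] by self-correcting registers and a two-dimensional clock.

## 2. The upper bounds

The algorithm is importance sampling, in the spirit of soft covering in information theory [10].

Fix $0<p<\varepsilon<1-1/k$ and $0<\eta\le(\varepsilon-p)/6$. Let $W(b\mid a)$ be the probability that the channel with error probability $p$, applied independently to each coordinate, turns $a\in[k]^n$ into $b$. Define
$$\tilde u_i(a)=\mathbb E_{b\sim W(\cdot\mid a)}\,u_i(a_i,b_{-i}).$$
Put $L=2^{(C_k(p)+\eta)n}$. Let $w(a,b)=k^nW(b\mid a)$ if this number is at most $L$, and $w(a,b)=0$ otherwise.

Draw $M=\lceil n^2L\rceil$ independent uniform profiles $b^1,\dots,b^M$. Query them and all their unilateral deviations, using at most $nkM$ queries. Set
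$$\hat u_i(a)=\frac1M\sum_{t=1}^M w(a,b^t)\,u_i(a_i,b^t_{-i}).$$

When $b\sim W(\cdot\mid a)$, the variable $\log(k^nW(b\mid a))$ is a sum of $n$ i.i.d. terms with mean $C_k(p)$, and its law does not depend on $a$. By the law of large numbers, $\mathbb E\,\hat u_i(a)=\tilde u_i(a)-o(1)$ uniformly.

Each summand of $\hat u_i(a)$ lies in $[0,L]$ and has mean at most 1, so its variance is at most $L$. By Bernstein's inequality, $\hat u_i(a)$ is further than $\eta$ from its mean with probability at most $2e^{-\eta^2n^2/3}$. A union bound over the $nk^n$ pairs $(i,a)$ shows that, with probability $1-o(1)$, we have $|\hat u_i(a)-\tilde u_i(a)|\le2\eta$ for all $i$ and $a$.

Compute an exact equilibrium $y$ of the game $\hat u$. Output $x$, where $x_i$ is $y_i$ passed through the channel. Since $u_i(a_i,x_{-i})=\tilde u_i(a_i,y_{-i})$, every action in the support of $y_i$ is a $4\eta$-best response to $x_{-i}$. Since $x_i\ge(1-p)y_i$, the profile $x$ is a $(p+4\eta)$-NE.

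In the communication model, the players first round their payoffs to multiples of $\eta$, which adds at most $2\eta$ to each regret. Each query then costs $O(n)$ bits. Letting $p\uparrow\varepsilon$ and $\eta\downarrow0$ proves the upper bounds in Theorem 1.

For Theorem 2, query every profile, or broadcast every payoff rounded to within $\varepsilon/2$, and output an exact equilibrium of the resulting game.

## 3. Registers

Let $d$ denote Hamming distance. A product distribution on $[k]^m$ is *$p$-close* to a word $c$ if, for each $i$, coordinate $i$ equals $c_i$ with probability at least $1-p$.

The noise in an equilibrium can depend on both the code and the codeword. We therefore need a coding theorem for an arbitrarily varying channel under maximal error, as in Csiszár and Körner [11]. We also need a decoding margin, so we give a direct proof.

**Lemma 4.** *Let $0<p<1/2$ and $0<R<C_k(p)$. There exist $\gamma>0$ and, for all large $m$, codes $\mathcal C_m\subseteq[k]^m$ of size at least $2^{Rm}$ with the following property. If $c\in\mathcal C_m$ and the law of $Y$ is $p$-close to $c$, then with probability $1-o(1)$,*
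$$d(Y,c')\ge d(Y,c)+\gamma m\qquad\text{for all }c'\in\mathcal C_m\setminus\{c\}.$$
*The $o(1)$ is uniform in $c$ and in the law of $Y$.*

*Proof.* Choose $\rho\in(p,1/2)$ with $C_k(\rho)>R$. Choose $\gamma>0$ with $p+2\gamma\le\rho$ and $2\gamma\le(1-2p)\rho$. For a law $x$ that is $p$-close to $c$, and a word $v$ with $d(c,v)>\rho m$, put
$$q(c,x,v)=\Pr_{Y\sim x}\big[d(Y,v)\le\rho m\ \text{ and }\ d(Y,v)<d(Y,c)+\gamma m\big].$$
Put $q(c,x,v)=0$ if $d(c,v)\le\rho m$. We use two bounds.

- We always have $q(c,x,v)\le e^{-\gamma^2m/2}$. Indeed, $d(Y,v)-d(Y,c)$ is a sum of $d(c,v)$ independent terms in $[-1,1]$, each with mean at least $1-2p$. If $d(c,v)>\rho m$, the sum has mean at least $2\gamma m$, and Hoeffding's inequality applies.
- For uniform $v$ we have $\mathbb E_v\,q(c,x,v)\le2^{-C_k(\rho)m}$, by the standard bound on the volume of a Hamming ball.

Draw $M=2\lceil2^{Rm}\rceil$ independent uniform words $c^1,\dots,c^M$. Fix $j$, condition on $c^j$, and fix a law $x$ that is $p$-close to $c^j$. The sum $\sum_{l\ne j}q(c^j,x,c^l)$ has independent terms in $[0,e^{-\gamma^2m/2}]$, and its mean is at most $1/(6m)$ for large $m$. The Chernoff bound gives
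$$\Pr\Big[\sum_{l\ne j}q(c^j,x,c^l)\ge\frac1m\Big]\le2^{-e^{\gamma^2m/2}/m}.$$

Call $x$ *rounded* if all its marginal probabilities are multiples of $m^{-2}$. There are at most $(m^2+1)^{km}$ rounded laws. The bound above is doubly exponentially small, so with probability $1-o(1)$ the sum is below $1/m$ for every $j$ and every rounded $x$ that is $p$-close to $c^j$.

Delete every $c^j$ that is within distance $\rho m$ of some $c^l$ with $l\ne j$. The expected fraction deleted is at most $M2^{-C_k(\rho)m}=o(1)$. Fix an outcome in which all the above sums are below $1/m$ and at least half the words remain. The remaining words form $\mathcal C_m$.

Let $c\in\mathcal C_m$, and let $Y$ have a rounded law that is $p$-close to $c$. By Hoeffding's inequality, $d(Y,c)\le(p+\gamma)m$ with probability $1-o(1)$. In that case any $c'$ violating the conclusion has $d(Y,c')\le\rho m$. So the failure probability is at most $1/m+o(1)$.

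Finally, any $p$-close law is within total variation distance $k/m$ of a rounded $p$-close law: round down the probabilities of the wrong letters. ∎

A *register* of length $m$ with alphabet $\Gamma$, where $2\le|\Gamma|\le2^{Rm}$, is a group of $m$ players together with an injection $c:\Gamma\to\mathcal C_m$. When the group plays the word $y$:

- its *value* is the symbol $z$ minimizing $d(y,c(z))$, with ties broken in a fixed way;
- its *margin* $\mu(y)$ is the second smallest of these distances minus the smallest;
- its *clarity* is $\pi(y)=\min\{1,\mu(y)/(\gamma m)\}$.

Changing one letter changes the margin by at most 2, and does not change the value if the margin exceeds 2. We will use the Efron–Stein inequality in this form: a function of $m$ independent variables, each of which can change it by at most 2, has variance $O(m)$.

**Lemma 5.** *Consider a sequence of registers with lengths $m\to\infty$, each playing a word $Y$ with independent letters. If $\mathbb E\,\pi(Y)$ has a positive limit, then the most likely value has probability $1-o(1)$.*

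*Proof.* By Efron–Stein, there is a constant $b>0$ such that $\mu(Y)\ge bm$ with probability $1-o(1)$. Suppose that along a subsequence every value has probability at most $1-\eta$, where $0<\eta\le1/3$. Then some set $U\subset\Gamma$ of values has probability in $[\eta,1-\eta]$. Consider
$$g(y)=\min_{z\notin U}d(y,c(z))-\min_{z\in U}d(y,c(z)).$$
We have $g(y)\ge\mu(y)$ if the value is in $U$, and $g(y)\le-\mu(y)$ otherwise. Hence $g(Y)$ has variance $\Omega(m^2)$. But one letter changes $g$ by at most 2, so the variance is $O(m)$, a contradiction. ∎

## 4. The hard search problem

Let $H=(V,E)$ be a publicly known digraph with a distinguished vertex $v_0$, and let $g:\Sigma\times\Sigma\to\{0,1\}$. Alice holds $\alpha\in\Sigma^E$ and Bob holds $\beta\in\Sigma^E$. An edge $e$ is *on* if $g(\alpha_e,\beta_e)=1$.

Count only the edges that are on. The vertex $v_0$ is *regular* if its (in-degree, out-degree) is $(0,1)$. Any other vertex is regular if this pair is $(0,0)$ or $(1,1)$. An irregular vertex always exists.

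**Fact A** (Göös and Rubinstein [6, §2.1, Theorem 2 and Lemmas 3–4]). *There are a constant $D\ge2$, a fixed finite gadget $g$ and, for all large $N$, a digraph $H$ on $N$ vertices with total degree at most $D$, such that finding an irregular vertex requires $N^{1-o(1)}$ bits of randomized communication.*

Every irregular vertex is a solution of their End-of-Line problem, and padding with isolated vertices creates no irregular ones. So their bound applies in this form.

We now lay out $H$ so that each step changes only a small part of a vertex's name. Fix $K\ge3$, let $B$ be a large integer, and take $N=B^{K-2}$. Given labels $\lambda:V\to[B]^K$, an edge $e=(v,w)$ and $0\le j\le K$, define
$$\lambda^j(e)=\big(\lambda(w)_1,\dots,\lambda(w)_j,\ \lambda(v)_{j+1},\dots,\lambda(v)_K\big).$$
For $1\le j\le K$, the *$j$-key* of $e$ is $\lambda^j(e)$ with coordinate $j$ deleted. It also equals $\lambda^{j-1}(e)$ with coordinate $j$ deleted.

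**Lemma 6.** *Let $T=2K^2D+2D+1$. For large $B$ there are an injective labelling $\lambda$ and tags $t:E\to[T]$ such that distinct edges with the same tag share no endpoint and have different $j$-keys for every $j$.*

*Proof.* Let $\lambda$ be a uniformly random injection. Fix $j$ and $K$ pairwise vertex-disjoint edges. With independent uniform labels, their $j$-keys would all coincide with probability $B^{-(K-1)^2}$. Conditioning the at most $2K$ relevant labels to be distinct at most doubles this probability. The union bound gives
$$2K(DN)^KB^{-(K-1)^2}=2KD^K/B<1.$$
So for some $\lambda$, no $K$ disjoint edges share a $j$-key, for any $j$.

Among the edges with a given $j$-key, the endpoints of a maximal disjoint family touch every edge. Hence at most $2KD$ edges have that key. Each edge therefore conflicts with at most $2K^2D+2D$ others, and greedy colouring gives the tags. ∎

Put $r=K+1$ and read indices modulo $r$. A *configuration* is a tuple $z=(z_0,\dots,z_K)\in[T]\times[B]^K$. A *$j$-node* is a configuration with coordinate $j$ omitted, written $z_{-j}$. Nodes with different $j$ are distinct.

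For each edge $e$ and each $0\le j\le K$, let $z=(t(e),\lambda^j(e))$ and create an *arc* from the $j$-node $z_{-j}$ to the $(j+1)$-node $z_{-(j+1)}$. This arc *carries* $z$, and it is on when $e$ is on.

By Lemma 6, the resulting graph is $H$ with each edge subdivided into $r$ arcs, together with isolated nodes. The vertex $v$ becomes the $0$-node $\lambda(v)$. Call $\lambda(v_0)$ the *source*, and define regularity for nodes as for vertices. The irregular nodes are exactly the labels of the irregular vertices.

For a node $\nu$, let $\alpha[\nu]\in\Sigma^D$ list Alice's symbols for the arcs at $\nu$, in a fixed order and padded to length $D$. From $\nu$ and $\alpha[\nu]$, Bob can tell which of these arcs are on.

## 5. The lower bounds in Theorems 1 and 2

For Theorem 1 fix $p\in(\varepsilon,1/2)$. For Theorem 2 fix any $p\in(0,1/2)$. Below, "equilibrium" means $\varepsilon$-NE in the first case and $\varepsilon$-WSNE in the second. Fix $0<R<C_k(p)$ and $K\ge3$.

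### 5.1 The game

Informally, the game stores a configuration in $r$ registers and has a clock hand. As the hand passes position $j$, register $j$ is rewritten from the others, while the others repeat their own values. One revolution traverses one edge of $H$.

The hand is pushed forward when the registers clearly show a point on a path, and backward otherwise. Repetition makes clarity all-or-nothing, so the hand can rest only at an irregular vertex, at the source, or at the centre of the clock. One extra term removes the last two resting points.

**Players.** Put
$$\ell=\lceil\sqrt n\rceil,\qquad m=\Big\lfloor\frac{n-(K+4)\ell}{K}\Big\rfloor,\qquad B=\lfloor2^{Rm}\rfloor.$$
The players form the following groups. Any left over have payoff 0.

- Registers $X_1,\dots,X_K$ have length $m$ and alphabet $[B]$.
- Register $X_0$ has length $\ell$ and alphabet $[T]$.
- Registers $M_0,\dots,M_K$ have length $\ell$ and alphabet $\Sigma^D$.
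- Two *clock groups* have $\ell$ players each.

**Quantities read from a pure profile.** Let $z_j$ and $\pi_j$ be the value and clarity of $X_j$. Put $\nu_j=z_{-j}$ and $P_j=\min_{l\ne j}\pi_l$.

Bob decides which arcs at $\nu_j$ are on by treating the value of $M_j$ as if it were $\alpha[\nu_j]$. Throughout the definition of the game, "on" refers to this decision. Define
$$I_j=P_j\cdot\mathbf 1[\text{an on arc enters }\nu_j],\qquad O_j=P_j\cdot\mathbf 1[\text{an on arc leaves }\nu_j],$$
$$S=P_0\cdot\mathbf 1[\nu_0\text{ is the source}].$$

For $l=1,2$, let $\varphi_l$ be the fraction of clock group $l$ playing action 1. Let $\tau_l$ be $(\varphi_l-\frac12)/(\frac12-p)$ truncated to $[-1,1]$. The *hand* is the complex number $\tau=\tau_1+\mathrm i\tau_2$. For $\tau\ne0$, the *time* is $\theta=\frac r{2\pi}\arg\tau\in\mathbb R/r\mathbb Z$.

Let $A$ be the function on $\mathbb R/r\mathbb Z$ that interpolates linearly between the values
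$$A(j-\tfrac13)=I_j,\qquad A(j+\tfrac13)=O_j .$$
Define
$$\sigma=\max\{0,2|\tau|-1\}\cdot(2A(\theta)-1),\qquad \chi=\max\{0,\ 1-8r\operatorname{dist}(\tau,[0,1])\},$$
$$F=(1+\mathrm i\sigma)\tau-2S\chi .$$
Here $\sigma=0$ at $\tau=0$, and $[0,1]$ is a segment of the real axis. Let $G=G_1+\mathrm iG_2$ be the point of the closed unit disc nearest to $\tau+F$. Then $G$ is a fixed continuous function of $\tau$, $S$ and the $I_j,O_j$.

We record one geometric fact:
$$\chi>0\ \text{ and }\ |\tau|\ge\tfrac14\quad\Longrightarrow\quad|\theta|<\tfrac18.\tag{1}$$
Indeed, the hypotheses give $\operatorname{Re}\tau>0$ and $|\sin\arg\tau|<1/(2r)$, so $|\arg\tau|<\pi/(4r)$.

**Instructions.** Each pure profile determines an instruction for each group.

- $M_j$ is told the symbol $\alpha[\nu_j]$.
- Clock group $l$ is told action 1 if $G_l>\tau_l$, and action 2 otherwise.
- If $|\tau|<1/4$, then $X_1,\dots,X_K$ are told the coordinates of the source, and $X_0$ is told the symbol 1.
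- If $|\tau|\ge1/4$, then $X_j$ follows one of three rules:
  - *Enter:* if $\theta\in(j-\frac23,j)$, it is told coordinate $j$ of the configuration carried by the on arc entering $\nu_j$.
  - *Leave:* if $\theta\in[j,j+\frac23)$, it is told coordinate $j$ of the configuration carried by the on arc leaving $\nu_j$.
  - *Hold:* otherwise, it is told its own value $z_j$.

If an arc named in a rule does not exist or is not unique, the instruction is the symbol 1.

**Payoffs.** A register player's *target* is its letter in the codeword of the instructed symbol. A clock player's target is the instructed action. Set $u_i(a)=1$ if $a_i$ equals player $i$'s target at the profile $(1,a_{-i})$, and $u_i(a)=0$ otherwise. Thus no player influences its own target.

The payoffs of the players in $M_0,\dots,M_K$ depend only on $\alpha$. All other payoffs depend only on $\beta$.

### 5.2 Every equilibrium reveals a solution

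**Proposition 7.** *For all large $n$, all $\alpha,\beta$ and every equilibrium $x$, the most likely values of $X_1,\dots,X_K$ form the label of an irregular vertex.*

*Proof.* Suppose not, and choose a counterexample for each of infinitely many $n$. Let $a\sim x$. A statement holds *with high probability* (w.h.p.) if, with probability $1-o(1)$, it holds at $a$ and at every profile differing from $a$ in one coordinate.

Pass to a subsequence along which $\mathbb E\,\tau(a)$ and all the $\mathbb E\,\pi_j(a)$ converge. By Efron–Stein, $\tau(a)$ and $\pi_j(a)$ converge in probability to these limits. Changing one action moves them by $o(1)$.

From now on, a real or complex quantity written without the argument $a$ denotes its limit. Call $X_j$ *clear* if $\pi_j>0$. By Lemma 5, a clear register has its most likely value $z_j$ w.h.p. This value may depend on $n$.

**Step 1: forcing.** Suppose that w.h.p. a group's instruction equals some nonrandom symbol or action. We say that the group is *forced* to it.

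Each member then earns at least $1-\eta$ from the corresponding target and at most $\eta$ from every other action, where $\eta=o(1)$ uniformly over the members. In an $\varepsilon$-NE, the member misses that target with probability at most $\varepsilon/(1-2\eta)\le p$, for large $n$. In an $\varepsilon$-WSNE it never misses, because $1-2\eta>\varepsilon$.

By Lemma 4, a register forced to a symbol has that value w.h.p., and its clarity tends to 1. A clock group forced to action 1 has $\tau_l=1$, and one forced to action 2 has $\tau_l=-1$.

**Step 2: Bob's decisions are correct.** If $P_j=0$, then $I_j(a)$ and $O_j(a)$ tend to 0, and so does $S(a)$ when $j=0$.

If $P_j>0$, all the registers $X_l$ with $l\ne j$ are clear. So w.h.p. $\nu_j(a)$ equals a nonrandom node $\nu_j$. Then $M_j$ is forced to $\alpha[\nu_j]$, and w.h.p. Bob correctly identifies the on arcs at $\nu_j$.

Moreover, *$\nu_j$ is regular whenever $P_j>0$*. For $j\neq0$ every $j$-node is regular. For $j=0$ this is our assumption that the proposition fails.

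After passing to a further subsequence, $I_j(a)$, $O_j(a)$ and $S(a)$ all converge in probability. Their limits satisfy the defining formulas, with "on" now having its true meaning. By continuity, $G(a)$ converges to the value $G$ computed from the limits.

**Step 3: the hand is at rest.** If $G_l>\tau_l$, then clock group $l$ is forced to action 1. This gives $\tau_l=1$, which contradicts $|G|\le1$. The case $G_l<\tau_l$ is symmetric. Hence $G=\tau$. By the definition of the nearest point, $|\tau|\le1$ and
$$F=\xi\tau\ \text{ for some real }\xi\ge0,\qquad\text{with }\xi=0\text{ unless }|\tau|=1.\tag{2}$$

**Step 4: if $\tau=0$, or if $S\chi>0$, then $S=1$.** If $\tau=0$, then $X_1,\dots,X_K$ are forced to the coordinates of the source, so $S=1$.

Suppose that $S\chi>0$. By (1), w.h.p. each of $X_1,\dots,X_K$ is told either its coordinate of the source or its own value. Since $S>0$, these two symbols coincide w.h.p. So the registers are again forced to the source, and $S=1$.

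**Step 5: the push is all-or-nothing.** Suppose that $|\tau|>1/4$. We claim:

$(*)$ *If $|\theta|<1/3$ and $S>0$, then $2A(\theta)-1=3\theta$. In all other cases $A(\theta)\in\{0,1\}$.*

*Case (a): $|\theta-j|<1/3$ for some $j$.* If $P_j=0$, then $A(\theta)=0$. Otherwise every $X_l$ with $l\ne j$ is clear and w.h.p. follows the hold rule. Each is therefore forced to its own value, so $P_j=1$.

The node $\nu_j$ is regular. If it is not the source, then $I_j=O_j\in\{0,1\}$. If it is the source, then $j=0$, $S=1$, $I_0=0$ and $O_0=1$, so $A(\theta)=(1+3\theta)/2$.

*Case (b): $\theta\in[j+\frac13,j+\frac23]$ for some $j$.* Here $A(\theta)$ is a convex combination of $O_j$ and $I_{j+1}$. Suppose that $A(\theta)>0$. Then at least one of the following holds.

- $O_j>0$ and $\theta<j+\frac23$. The regular node $\nu_j$ then has a unique outgoing on arc, carrying some configuration $z^*$. The leave rule applies to $X_j$ w.h.p. and forces it to $z^*_j$.
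- $I_{j+1}>0$ and $\theta>j+\frac13$. The regular node $\nu_{j+1}$ then has a unique incoming on arc, carrying some configuration $z^*$. The enter rule applies to $X_{j+1}$ w.h.p. and forces it to $z^*_{j+1}$.

Either way, all of $X_0,\dots,X_K$ are clear, and their values form the configuration $z^*$ carried by an on arc from $\nu_j$ to $\nu_{j+1}$. By Step 2, both nodes are regular and Bob's decisions at both are correct. This arc is thus the only on arc leaving $\nu_j$ and the only one entering $\nu_{j+1}$.

At times near $\theta$, the only rules in use are leave for $X_j$, enter for $X_{j+1}$, and hold. Each of these gives the corresponding coordinate of $z^*$ w.h.p. So every $X_l$ is forced and has clarity 1. Hence $O_j=I_{j+1}=1$ and $A(\theta)=1$. This proves $(*)$.

**Step 6: the hand cannot be at rest.** First suppose that $S\chi=0$. Since $\chi=1$ at the origin, Step 4 gives $\tau\ne0$. Now $F=(1+\mathrm i\sigma)\tau$, so (2) gives $\xi=1$, $|\tau|=1$ and $\sigma=0$. Thus $A(\theta)=1/2$. By $(*)$, we have $S>0$ and $\theta=0$. But then $\tau=1$ and $\chi=1$, contradicting $S\chi=0$.

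Now suppose that $S\chi>0$, so $S=1$ by Step 4. If $|\tau|\le1/2$, then $\sigma=0$. Otherwise (1) and $(*)$ give $\sigma=3\theta(2|\tau|-1)$ with $|\theta|<1/8$. In both cases $\sigma\operatorname{Im}\tau\ge0$. By (2),
$$0=\operatorname{Re}\tau\operatorname{Im}F-\operatorname{Im}\tau\operatorname{Re}F=\sigma|\tau|^2+2\chi\operatorname{Im}\tau .$$
The two terms on the right cannot have opposite signs, so both vanish. Hence $\tau$ is real and $F=\tau-2\chi$.

If $\tau\in[0,1]$, then $\chi=1$ and $F<0\le\xi\tau$, contradicting (2). If $\tau<0$, then $\chi>0$ gives $|\tau|<1$. So (2) requires $F=0$, whereas $F<0$. ∎

### 5.3 Conclusion of the proofs

Given a protocol for finding equilibria, Alice simulates the players in $M_0,\dots,M_K$ and Bob simulates the rest. By Proposition 7 they find an irregular vertex. This works even if each player learns only its own strategy, because Bob simulates all of $X_1,\dots,X_K$.

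By Fact A, the number of bits communicated is at least
$$\big(B^{K-2}\big)^{1-o(1)}=2^{(R(1-2/K)-o(1))\,n}.$$
A payoff query to these games can be simulated with $n$ bits, so the same bound holds for queries.

For Theorem 1, let $K\to\infty$, $R\uparrow C_k(p)$ and $p\downarrow\varepsilon$. For Theorem 2, let $p\downarrow0$ instead, so that $C_k(p)\to\log k$. Together with Section 2, this proves both theorems. ∎

## 6. Proof of Theorem 3

When $\varepsilon\ge1/2$, noisy versions of two different codewords can have the same law, so Lemma 4 fails. We use list decoding instead, and eliminate list entries over several rounds. Multi-round filtering was used for hardness amplification with large action sets in [8]. Notation in this section is independent of Sections 3–5.

Let $\|z\|^2=\frac1d\sum_jz_j^2$ on $\mathbb R^d$.

**Fact B** (Rubinstein [4, §§3–4]; see also [5]). *There are constants $\delta,c,\Lambda>0$ such that the following holds for all large $d$. Given oracle access to a $\Lambda$-Lipschitz map $f:[0,1]^d\to[0,1]^d$, a randomized algorithm needs $2^{cd}$ evaluations to find $z$ with $\|f(z)-z\|\le\delta$.*

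Define $\gamma>0$ by $1-\varepsilon=1/k+7\gamma$. Choose the following constants, in order:

- an integer $r>2/\gamma^2$, and $\kappa=\delta^2/(16r)$;
- an integer $t$ with $(1-\kappa)^t\le\gamma^2/4$;
- $\omega=\frac\delta4\min\{\gamma,\delta/4\}$;
- an integer $q\ge\max\{r/\omega,\ 2t/\gamma\}$.

Let $\mathcal Y$ be the set of tuples $y=(y_1,\dots,y_r)$ with each $y_j\in\{0,\frac1q,\dots,1\}^d$. Let $\Delta(y,y')$ be the average absolute difference over the $rd$ coordinates. Take $d=\lfloor c'n\rfloor$, where the constant $c'>0$ is chosen last, small enough for the two union bounds below. This is possible because $|\mathcal Y|=e^{O(d)}$.

**The filter.** Given scores $s:\mathcal Y\to[0,1]$, define points $z_1,\dots,z_r\in[0,1]^d$ recursively. Put
$$P_j(y)=\max\{0,\ \tfrac1k+2\gamma-s(y)\}+\sum_{l<j}\|y_l-f(z_l)\|.$$
Let $\nu_j$ be a distribution on $\mathcal Y$ minimizing
$$\Phi_j(\nu)=\omega\|\mathbb E_\nu y_j\|^2+\mathbb E_\nu P_j(y),$$
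and set $z_j=\mathbb E_{\nu_j}y_j$. Finally, let $y(s)\in\mathcal Y$ be $(f(z_1),\dots,f(z_r))$ rounded to a nearest grid point. Computing $y(s)$ takes $r$ evaluations of $f$.

The filter is stable. By first-order optimality,
$$\Phi_j(\nu)\ge\Phi_j(\nu_j)+\omega\|\mathbb E_\nu y_j-z_j\|^2\qquad\text{for every }\nu.$$
Apply this to two score functions $s,s'$, each at the other's minimizer, and add. This gives $\omega\|z_j-z_j'\|^2\le\|P_j-P_j'\|_\infty$. Since $f$ is Lipschitz and $1/q\le\gamma/(2t)$, induction on $j$ gives a constant $\zeta>0$, independent of $d$ and $f$, such that
$$\|s-s'\|_\infty\le\zeta\quad\Longrightarrow\quad\Delta(y(s),y(s'))\le\gamma/t.\tag{3}$$

**Hashing.** Split the players into $J=\lceil4/\zeta\rceil$ groups of nearly equal size. For large $n$, each has at most $\zeta n/2$ players.

Give each player $i$ an independent random function $h_i:\mathcal Y\to[k]$, built as follows. Compare $t$ independent uniform coordinates of $y$ with $t$ independent uniform thresholds in $[0,1]$. Then apply a uniformly random function $\{0,1\}^t\to[k]$ to the results. We have
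$$\Pr[h_i(y)=h_i(y')]=\tfrac1k+(1-\tfrac1k)(1-\Delta(y,y'))^t.$$
By Hoeffding's inequality and a union bound, we can fix the $h_i$ so that, in every group and for every pair $y,y'$, the fraction of agreements is within $\gamma^2/4$ of this probability. Consequently:

- **(H1)** If $\Delta(y,y')\ge\kappa$, then $h_i(y)=h_i(y')$ for at most a fraction $1/k+\gamma^2/2$ of all players.
- **(H2)** If $\Delta(y,y')\le\gamma/t$, then $h_i(y)\ne h_i(y')$ for at most a fraction $2\gamma$ of each group.

**The game.** For a pure profile $a$, let $s_a(y)$ be the fraction of players $i$ with $a_i=h_i(y)$. For a group $I$, let $a^I$ be $a$ with the actions of $I$ reset to 1. A player $i\in I$ has target $h_i(y(s_{a^I}))$. It is paid 1 for playing the target and 0 otherwise. One payoff query can be answered with $Jr$ evaluations of $f$.

**Analysis.** Let $x$ be an $\varepsilon$-NE and put $s=\mathbb E_{a\sim x}s_a$. Run the filter on $s$, obtaining $P_j$, $\nu_j$, $z_j$ and $y^*=y(s)$. We show that $\|f(z_j)-z_j\|\le\delta$ for some $j$.

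By Hoeffding's inequality and a union bound, $\|s_a-s\|_\infty\le\zeta/2$ with probability $1-o(1)$. In that case $\|s_{a^I}-s\|_\infty\le\zeta$ for every group $I$. Let $e_i$ be the probability that player $i$'s target differs from $h_i(y^*)$. By (3) and (H2), the average of the $e_i$ is at most $2\gamma+o(1)$.

Player $i$ earns $1-e_i$ by playing $h_i(y^*)$, and earns at most $x_i(h_i(y^*))+e_i$ under $x$. Hence $x_i(h_i(y^*))\ge1-\varepsilon-2e_i$. Averaging gives $s(y^*)\ge1/k+2\gamma$ for large $n$.

It follows that $P_j(y^*)\le r/q\le\omega$ for every $j$. Comparing $\nu_j$ with the point mass at $y^*$ gives $\mathbb E_{\nu_j}P_j\le2\omega$.

Suppose that $\|f(z_j)-z_j\|>\delta$ for all $j$. By convexity, $\mathbb E_{\nu_j}\|y_j-f(z_j)\|>\delta$. These distances are at most 1, so $\|y_j-f(z_j)\|\ge\delta/2$ with $\nu_j$-probability at least $\delta/2$. Therefore some $y^j\in\mathcal Y$ satisfies
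$$\|y^j_j-f(z_j)\|\ge\delta/2,\qquad P_j(y^j)\le4\omega/\delta=\min\{\gamma,\delta/4\}.$$
In particular $s(y^j)\ge1/k+\gamma$. For $j<l$ we have $\|y^l_j-f(z_j)\|\le\delta/4$. Hence $\|y^j_j-y^l_j\|\ge\delta/4$, and so $\Delta(y^j,y^l)\ge\kappa$.

We finish with the argument behind the Johnson bound. Equip $\mathbb R^{n\times k}$ with $1/n$ times the standard inner product, and let $v^j(i,b)=\mathbf 1[h_i(y^j)=b]-1/k$. The vectors $x$ and $v^j$ have norm at most 1. Also $\langle v^j,x\rangle\ge\gamma$, and (H1) gives $\langle v^j,v^l\rangle\le\gamma^2/2$ for $j\ne l$. By Cauchy–Schwarz,
$$r^2\gamma^2\le\Big\langle\sum_jv^j,\sum_jv^j\Big\rangle\le r+r^2\gamma^2/2,$$
contradicting $r>2/\gamma^2$.

Thus an algorithm making $Q$ payoff queries yields a $\delta$-approximate fixed point after $JrQ+r$ evaluations of $f$. By Fact B, $Q=2^{\Omega(n)}$. ∎

## 7. What remains open

For $k\ge3$ and $1/2\le\varepsilon<1-1/k$, we have shown that the query exponent is positive and at most $C_k(\varepsilon)$. We have not determined its value, and we prove no communication lower bound for $\varepsilon$-NE in this range.
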